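\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Esp}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}

\begin{document}
\title[The Coulomb gas in a weak crystal field]{Phase Transitions for the Two-Dimensional Coulomb Gas in an Arbitrarily Weak Crystal Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
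We prove spontaneous symmetry breaking at fixed low temperature for the two-dimensional one-component plasma in the continuum, in the presence of an arbitrarily weak crystal field. When the field is a translation-invariant pair potential with square symmetry, the gas has long-range orientational order, and its microscopic free energy has two minimizers exchanged by a quarter turn. When the field is a fine periodic substrate, the gas forms a triangular crystal with Bragg peaks that are absent from the substrate. No defect is excluded from the model.

The proof is a Peierls argument which uses neither reflection positivity nor a cluster expansion. It relies on the recently established universal optimality of the triangular lattice. The case of zero field remains open.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
Let $g(x)=-\log|x|$. Let $\T$ be a flat two-dimensional torus of integer area $n$, and let $g_\T$ solve $-\Delta g_\T=2\pi(\delta_0-1/n)$. A configuration $X$ of $n$ points of $\T$ has energy
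\begin{equation}\label{Ham}
\mathcal H(X):=\sum_{x\ne y\in X}(g_\T+\varphi)(x-y)+\sum_{x\in X}\mathsf v(x).
\end{equation}
We write $\PP$ for the Gibbs measure, with density proportional to $\exp(-\frac\beta2\mathcal H)$, and $\Esp$ for the expectation. For $\varphi=\mathsf v=0$ this is the Coulomb gas, or one-component plasma, at unit density. We call the short-range pair potential $\varphi$, or the substrate $\mathsf v$, a \emph{crystal field}.

Let $\Lambda$ be the triangular lattice of density one containing $(r_0,0)$, where $r_0=(2/\sqrt3)^{1/2}$. Put $\Lambda_+=\Lambda$, and let $\Lambda_-$ be its image under a quarter turn. Fix a smooth $\varrho\ge0$ supported in $(1,3/2)$ with $\varrho(r_0)=1$. Our basic example of a pair potential is
\begin{equation}\label{example}
a(x)=h\,\varrho(|x|)\sin^2(6\arg x),
\end{equation}
where $h>0$ is as small as one likes. With $\varphi=a$ and $\mathsf v=0$, the model is invariant under all translations and under quarter turns.

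\subsection{The microscopic behavior: free energy}
Lebl\'e and Serfaty \cite{LS} proved that the empirical field of the Coulomb gas obeys a large deviation principle, and that it concentrates on the minimizers of a free energy. With the contribution of $\varphi$ included, their functional reads
\begin{equation}\label{F}
\cF_\beta^\varphi(P):=\frac\beta2\Big(\mathbb W(P)+\int\varphi\,d\rho_P\Big)+\mathsf{ent}[P|\Pi].
\end{equation}
Here $P$ is a stationary point process of intensity one, $\rho_P$ is its reduced two-point correlation measure, $\mathbb W$ is the renormalized energy, and $\mathsf{ent}$ is the specific relative entropy with respect to the Poisson process $\Pi$ of intensity one. They asked whether the minimizer is unique, and whether some form of crystalline order appears at finite $\beta$.

To measure the local orientation, let $S(x)$ be the projection on $[-1,1]$ of
\[
\sum_{y\ne z\in X}(3-|y-x|)_+\,\varrho(|y-z|)\cos\big(6\arg(y-z)\big).
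\]
This is a bounded, continuous, local observable. It changes sign under a quarter turn, and it equals $\pm1$ when $X$ is close, near $x$, to a translate of $\Lambda_\pm$.

\subsection{Main results: long-range order and non-uniqueness}
In the first two theorems $\mathsf v=0$ and $\varphi=a+b$. The assumptions on $a$ are given in Section \ref{sec:def}, and they hold for \eqref{example}. The term $b$ is a further small perturbation, which shows that no fine tuning is involved. We use square tori $\T=\R^2/\ell\Z^2$ with $n=\ell^2$. We call $n$ \emph{admissible} if $n=2pq$ for positive integers with $|p-\sqrt3q|\le1$.

\begin{theo}[Orientational long-range order]\label{th1}
Let $a$ satisfy \textup{(H1)--(H2)} and let $\theta\in(0,1)$. There exist $\beta_0$, $n_0$ and $b_0>0$ such that, for all $\beta\ge\beta_0$, all $b$ satisfying \textup{(H3)} and all admissible $n\ge n_0$,
\[
\Esp[S(x)S(y)]\ge1-\theta\qquad\text{for all }x,y\in\T.
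\]
\end{theo}

By symmetry $\Esp[S(x)]=0$. The temperature does not depend on $n$.

\begin{theo}[Non-uniqueness of minimizers]\label{th2}
For the same parameters, $\cF_\beta^{a+b}$ has two minimizers $P_+,P_-$ which are exchanged by a quarter turn and satisfy $\pm\Esp_{P_\pm}[S(0)]\ge1-\theta$. In particular
\[
t\mapsto\inf_P\big(\cF_\beta^{a+b}(P)-t\,\Esp_P[S(0)]\big)
\]
is not differentiable at $t=0$.
\end{theo}

Thus every neighborhood of the Coulomb interaction contains an open set of translation-invariant, square-symmetric interactions which have a phase transition.

\subsection{Crystallization on a weak substrate}
The same method applies to the pure Coulomb interaction, $\varphi=0$, on a substrate which may be both arbitrarily weak and arbitrarily fine.

\begin{theo}[Positional long-range order]\label{th3}
Let $k\ge2$ be a power of $2$. Let $\mathsf v\ge0$ be a $C^2$ function which is periodic under $\Lambda/k$ and vanishes exactly on $\Lambda/k$. For every $\theta>0$ there exist $\beta_0$, $N_0$ and a rectangular sublattice $\Gamma\subset\Lambda$ such that, for $\beta\ge\beta_0$ and $\T=\R^2/N\Gamma$ with $N\ge N_0$,
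\[
\Esp\Big|\frac1n\sum_{x\in X}e^{i\xi\cdot x}\Big|^2\ge1-\theta ,
\]
where $\xi$ is any shortest nonzero vector of the reciprocal lattice of $\Lambda$.
\end{theo}

The sum has expectation zero, since $\xi$ is not in the reciprocal lattice of $\Lambda/k$.

We do not settle the case $\varphi=\mathsf v=0$: our threshold $\beta_0$ depends on the strength of the field. Nor do we study the perturbed models at high temperature. By a phase transition we mean the coexistence of phases, as in Theorem \ref{th2}.

\subsection{Motivation}
Simulations have long indicated that the plasma freezes near $\beta=140$ \cite{CLWH}. One of its main realizations is the system of vortices in a superconducting film. There the host material always provides a crystal field. A tetragonal host selects orientations of the vortex lattice \cite{Kogan}, and an array of pinning sites acts as a substrate \cite{FT}.

The weak field removes few of the mathematical difficulties. The interaction is not summable, the particles carry no labels, and vacancies, dislocations and grain boundaries are all allowed. In Theorems \ref{th1} and \ref{th2} the continuous translation symmetry remains. Each phase therefore has a continuum of ground states, and phonons of arbitrarily low energy.

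\subsection{Related works}
At zero temperature, the minimality of the triangular lattice was conjectured by Sandier and Serfaty \cite{SS} and proved in 2026 \cite{OAI1,OAI2}, see also \cite{MS}. We use the stronger statement of universal optimality \cite{OAI1}. Its connection with the Coulomb energy is due to Petrache and Serfaty \cite{PS}. A quantitative rigidity estimate, close in spirit to our Lemma \ref{lem:N}, is announced in \cite{Abr}.

At positive temperature, Boursier and Lebl\'e recently established a fluid phase for the isotropic plasma \cite{BL}. Lebl\'e proved that its local limits are translation-invariant \cite{L}. For the one-dimensional log-gas the minimizer of the free energy is unique \cite{EHL}. Crystalline order in Coulomb systems was known on the line and in tubes \cite{Kunz,AJJ}, and for reflection positive lattice gases \cite{FILS}. To our knowledge, Theorems \ref{th1}--\ref{th3} are the first results on the breaking of a spatial symmetry at positive temperature for a continuum Coulomb gas which is infinite in more than one direction.

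Phase transitions for other continuum systems were obtained in \cite{Ruelle,LMP,OAI3}. Crystalline order for models built on a reference lattice was proved in \cite{HMR,GT}.

\subsection{Outline of the proof, plan of the paper}
A wall between the orientations $\Lambda_+$ and $\Lambda_-$ costs an energy proportional to its length. To run a Peierls argument, one must replace the phase inside the wall by the other phase. The symmetry cannot do this directly, because a quarter turn also turns the enclosed region. One needs to know that the two phases have the same free energy in a region of \emph{arbitrary shape}, up to a small multiple of the perimeter. In Pirogov--Sinai theory this comes from a cluster expansion, which the phonons prevent here. We use three other ingredients.

\begin{enumerate}
\item Universal optimality implies, by compactness, that the excess energy controls the amount of defects linearly (Section \ref{sec:energy}).
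\item Two crystals with the same orientation can be glued at an arbitrarily small cost per unit length, whatever their relative translation (Section \ref{sec:screen}). A straight interface would carry a line charge. We use instead a zigzag of shear bands, which are neutral. This is a refinement of the screening procedure of \cite{SS,LS}.
\item Shearer's entropy inequality and translation invariance bound the partition function of any region from below. Applied to the complement, this gives an upper bound (Section \ref{sec:perim}).
\end{enumerate}

The third step needs walls to be rare, and it proves that they are much rarer. Continuity in the parameters closes the argument (Section \ref{sec:main}); it plays the role of the induction on the volume in \cite{Z}. Section \ref{sec:add} contains the link with \eqref{F} and the proof of Theorem \ref{th3}.

\subsection{Open questions}
\begin{itemize}
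\item Can one let $h\to0$ in \eqref{example} at fixed $\beta$? This would give orientational order for the isotropic plasma. Our estimates do not exclude a slow drift of the orientation caused by very sparse dislocations.
\item Do the results hold for Riesz gases? Our screening uses the locality of Gauss's law.
\end{itemize}

\section{Assumptions and main definitions}\label{sec:def}
Until Section \ref{sec:substrate} we work in the setting of Theorem \ref{th1}.

\subsection{The assumptions}
Fix a range $R_0$.
\begin{itemize}
\item[(H1)] $a\ge0$ is $C^2$, supported in $B(0,R_0)$, and invariant under a quarter turn.
\item[(H2)] $\sum_{v\in\Lambda\setminus\{0\}}a(e^{i\alpha}v)=0$ if and only if $\alpha\in\frac\pi6\Z$.
\item[(H3)] $b$ is lower semi-continuous, invariant under a quarter turn, and satisfies $0\le b\le b_0\1_{B(0,R_0)}$.
\end{itemize}

For a periodic configuration $X$ of density one, $[t]$ denotes the average of a function $t(x)$ over the points of $X$. For radial $F$ we set
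\[
\Delta_X(F):=\Big[\sum_{y\in X\setminus\{x\}}F(x-y)\Big]-\sum_{v\in\Lambda\setminus\{0\}}F(v).
\]
The one deep result that we import is the universal optimality theorem of the preprint \cite{OAI1}, in the following form: \emph{for every periodic $X$ of density one,}
\begin{equation}\label{UO}
\Delta_X\big(e^{-\alpha|\cdot|^2}\big)\ge0\qquad\text{for all }\alpha>0 .
\end{equation}

\subsection{States and their energy}
Let $\chi$ be a smooth radial probability density supported in $B(0,1)$, and let $u:=g-\chi*\chi*g$. By Newton's theorem, $u$ is nonnegative and supported in $B(0,2)$.

A \emph{state} is a pair $\omega=(X,E)$, made of a point configuration and a vector field $E\in L^2_{\rm loc}$, such that
\begin{equation}\label{Gauss}
-\dv E=2\pi(\chi*X-1).
\end{equation}
Its energy is the nonnegative measure
\[
e_\omega:=\sum_{x\in X}\delta_x\sum_{y\ne x}(u+a)(x-y)+\frac{|E|^2}{2\pi}\,dx .
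\]
A periodic $X$ of density one has a canonical field $E_X$, which is the gradient of a periodic function. Any other periodic solution of \eqref{Gauss} differs from $E_X$ by a field orthogonal to it.

The \emph{perfect states of type} $\tau\in\{+,-\}$ are the translates of $\omega_\tau:=(\Lambda_\tau,E_{\Lambda_\tau})$. They all have the same mean energy $w$. Let $D_\pm$ be the Voronoi hexagon of $\Lambda_\pm$, and put
\[
\kappa:=\chi*\1_{D_+}*\1_{D_+}*\1_{D_-}*\1_{D_-},\qquad
\bar e_\omega:=\kappa*e_\omega-w\ \ge-w.
\]
The Fourier transform of $\kappa$ vanishes to second order at the nonzero reciprocal vectors of $\Lambda_\pm$. In particular $\bar e\equiv0$ for perfect states.

A state is \emph{finite} if it is periodic, or if it equals a perfect state outside a bounded set. We then set $H(\omega):=\int\bar e_\omega$, where the integral is over a period cell or over the plane.

A configuration of $n$ points of $\T$ is identified with the state $(X,E_X)$. Since $g_\T-\chi*\chi*g_\T-u$ is constant, we have
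\[
\mathcal H(X)=H(X)+b(X)+\text{const},\qquad b(X):=\sum_{x\ne y}b(x-y).
\]
We normalize the partition function as
\[
Z:=\int\1_{|X|=n}\,e^{-\frac\beta2(H(X)+b(X))}\,d\Pi_\T(X).
\]

Fix $R\ge10$ such that $\kappa,u,a,b$ are supported in $B(0,R/4)$. The local size of a state is
\[
m_\omega(x):=|X\cap B(x,R)|^2+\int_{B(x,R)}|E|^2+\sum_{y\ne z\in X\cap B(x,R)}u(y-z),
\]
so that $|\bar e_\omega|\le C(1+m_\omega)$.

A point $x$ is \emph{$(r,\eta,\tau)$-perfect} for $\omega$ if there is a perfect state $(X_*,E_*)$ of type $\tau$ with the following two properties: $\|E-E_*\|_{L^2(B(x,r))}\le\eta$, and $X$ coincides in $B(x,r)$ with a configuration obtained by moving each point of $X_*$ by at most $\eta$. It is \emph{$(r,\eta)$-perfect} if this holds for some $\tau$.

\subsection{Parameters and blocks}
The parameters are chosen in the following order.
\begin{enumerate}
\item $\delta$ is small, and $L:=\delta^{-2}$.
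\item $\eta$ is small.
\item $K_0$ is large. We put $N:=\lfloor\ell/K_0\rfloor$ and $K:=\ell/N\in[K_0,2K_0]$.
\item $\vartheta:=b_0+1/\log\beta_0+1/n_0$ is small.
\end{enumerate}
Constants $C,c>0$ depend only on $a$ and $R_0$, and \emph{never on these parameters}. We write
\[
\ep:=\beta\delta K .
\]

The torus is divided into $N^2$ square \emph{blocks} of side $K$. Two blocks are adjacent if they share at least a corner. Connectedness refers to this relation, unless we say edge-connected. For a set $A$ of blocks, $|A|$ is its cardinality, $A^{[j]}$ is the set of blocks within $j$ steps of $A$, and $\partial A$ is the set of blocks of $A$ adjacent to $A^c$. We identify a set of blocks with its union. A subset of $\T$ is \emph{small} if it lies in a square of side $\ell/2$; it can then be lifted to the plane.

Let $C_0$ be the constant of Proposition \ref{prop:stab} below. A block $B$ is \emph{good of type $\tau$} if
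\begin{equation}\label{good}
\operatorname{area}\{x\in B^{[2]}\text{ not }(5L,\eta,\tau)\text{-perfect}\}\le\delta K^2,
\qquad\int_{B^{[2]}}(m_\omega-C_0)_+\le\sqrt\delta K .
\end{equation}
It is \emph{bad} if it is good of neither type. Adjacent good blocks have the same type.

\subsection{Contours}
A \emph{contour} is a connected component of $\mathcal B^{[3]}$, where $\mathcal B$ is the set of bad blocks. If $A$ is a contour, all blocks of $\partial A$ are good, and at least $|A|/49$ bad blocks $B$ satisfy $B^{[3]}\subset A$.

A contour is \emph{short} if $|A|\le N/100$, and \emph{long} otherwise. The \emph{filling} $\bar A$ of a short contour is the union of $A$ and of the edge-connected components of $A^c$ that it surrounds. Two fillings are either nested or non-adjacent, and the blocks adjacent to a filling from outside form a connected set.

Consequently, when all contours are short, the blocks outside all fillings form a connected set of good blocks. Let $\cG_\tau$ be the event that all contours are short and that these blocks have type $\tau$. We set
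\[
\Theta:=\PP(\text{some contour is long})+\sum_{A\text{ short},\ B_0\in\bar A}|\bar A|\;\PP(A\text{ is a contour}),
\]
where $B_0$ is any fixed block.

\subsection{Pieces and their partition functions}
A \emph{piece} is a pair $(U,M)$ of disjoint sets of blocks with $U^{[1]}\subset U\cup M$. We call $M$ its margin. We only consider \emph{inner} pieces, for which $U\cup M$ is small, and \emph{outer} pieces, for which $U^c$ is small. In both cases a lift of the small set is fixed.

A \emph{$\tau$-completion} of a configuration $Y\subset U$ is a state $\omega'=(X',E')$, on $\R^2$ for an inner piece and on $\T$ for an outer one, such that
\[
X'\cap U=Y,\qquad\omega'=\omega_\tau\text{ outside }U\cup M,\qquad\int_Bm_{\omega'}\le C_1K^2\ \text{ for all }B\in M.
\]
Here $C_1$ is the constant of Proposition \ref{prop:screen}. We let $G_\tau^{U,M}(Y):=b(Y)+\inf H(\omega')$, the infimum being over the $\tau$-completions of $Y$, and
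\[
Z_\tau(U,M):=\int e^{-\frac\beta2G^{U,M}_\tau(Y)}\,d\Pi_U(Y).
\]

\section{Preliminaries on the energy}\label{sec:energy}

\subsection{Stability of the ground states}
\begin{prop}\label{prop:stab}
There are $C_0$ and $c>0$, and for all $r,\eta'>0$ a constant $c(r,\eta')>0$, such that every finite state satisfies
\[
H(\omega)\ge c\int(m_\omega-C_0)_+,\qquad
H(\omega)\ge c(r,\eta')\operatorname{area}\{x\text{ not }(r,\eta')\text{-perfect}\}.
\]
\end{prop}

A compact perturbation of a perfect state can be repeated periodically, so it suffices to treat periodic states. Let $X$ be periodic of density one. Let $\cE_0(X)$ be the mean of $\bar e$ for the state $(X,E_X)$, with the term $a$ omitted.

\begin{lem}\label{lem:heat}
$\displaystyle\cE_0(X)=\int_0^\infty\Delta_X\big(e^{-\alpha|\cdot|^2}\big)\frac{d\alpha}{2\alpha}$.
\end{lem}
\begin{proof}
This is the heat kernel representation used in \cite{PS}. In terms of Fourier coefficients, put $\widehat\Delta(q):=\sum_{k\ne0}q(k)(|\hat X_k|^2-|\hat\Lambda_k|^2)$. Then $\Delta_X(F)=\widehat\Delta(\hat F)$ for radial Schwartz functions $F$, and
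\begin{equation}\label{E0}
\cE_0=\Delta_X(u)+\widehat\Delta\big(2\pi\hat\chi^2/|k|^2\big).
\end{equation}
Let $g_1:=\int_1^\infty e^{-\alpha|\cdot|^2}\frac{d\alpha}{2\alpha}$. The function $u-g_1$ is Schwartz, with Fourier transform $2\pi(e^{-|k|^2/4}-\hat\chi^2)/|k|^2$. Hence
\[
\cE_0=\Delta_X(g_1)+\widehat\Delta\big(2\pi e^{-|k|^2/4}/|k|^2\big).
\]
The two terms are the contributions of $\alpha>1$ and of $\alpha<1$.
\end{proof}

Fix two smooth radial functions. The function $\psi\ge0$ is supported in $\{|z|\le\frac32r_0\}$, is positive for $|z|\le\frac12r_0$, and equals $(|z|-r_0)^2$ for $\frac12r_0\le|z|\le\frac54r_0$. The function $\psi_0$ is supported in $\{\frac34r_0\le|z|\le\frac54r_0\}$ and equals $|z|-r_0$ near $|z|=r_0$. Both vanish on $\Lambda\setminus\{0\}$. For $x\in X$, put
\[
s(x):=\min\Big(1,\sum_{y\ne z\in X\cap B(x,3)}\psi(y-z)\Big).
\]
The \emph{neighbors} of $x$ are the other points within distance $\frac54r_0$. Call $x$ \emph{regular} if it has six neighbors and $s(x)\le s_0$, where $s_0$ is a small constant. With $\Vor(x)$ the area of the Voronoi cell, the density of defects is
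\[
\cN(X):=\Delta_X(\psi)+\big[\1_{\rm irregular}(1+\Vor)\big].
\]
The next lemma adapts the resummation of long bonds of Theil \cite{Th}.

\begin{lem}\label{lem:geo}
There are a radial $F_*\in C_c^\infty$ and a Schwartz seminorm $\|\cdot\|_*$ such that, for every $X$ and every radial Schwartz function $F$,
\[
\cN(X)\le\Delta_X(F_*),\qquad|\Delta_X(F)|\le\|F\|_*\,\cN(X).
\]
\end{lem}
\begin{proof}
\emph{Step 1. Counting.} Tile the plane by squares $Q$ of diameter $r_0/2$, containing $n_Q$ points. The average of $n_Q(n_Q-1)$ is at most $C\Delta_X(\psi)$. Writing $n_Q\le1+(n_Q-1)_+$, we get for every periodic $Y\subset X$ and $\rho\ge1$
\begin{equation}\label{count}
\big[\1_Y(x)\,|X\cap B(x,\rho)|\big]\le C\rho^2\big([\1_Y]+\Delta_X(\psi)\big).
\end{equation}
The points having another point within distance $r_0/2$ have density at most $C\Delta_X(\psi)$, and the remaining points are separated. Hence $[s]\le C\Delta_X(\psi)$.

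\emph{Step 2. Voronoi areas.} Let $\lambda(x):=\sum_y\psi_0(x-y)$. If $s(x)\le s_0$, the neighbors of $x$ lie at distance $r_0+O(\sqrt{s})$ from $x$, and at distance at least $r_0-O(\sqrt s)$ from each other. So there are at most six of them.

If there are six, they lie within $O(\sqrt s)$ of a regular hexagon. They determine the Voronoi cell, because $1/\sqrt3<5/8$. Moving one neighbor radially by $t$ moves a side of length $r_0/\sqrt3$ by $t/2$, and a tangential move has no first-order effect. Thus
\begin{equation}\label{vor}
\Vor(x)=1+\gamma\lambda(x)+O(s(x)),\qquad\gamma:=\frac{r_0}{2\sqrt3}.
\end{equation}
If there are at most five, the cell contains the disc of radius $r_0/\sqrt3$ with at most five caps removed, whereas the regular hexagon has six removed. Then $\Vor(x)\ge1+c$, while $\lambda(x)=O(\sqrt{s_0})$.

By Step 1, the points with $s>s_0$ contribute $O(\Delta_X(\psi))$ to $[1+|\lambda|]$. Since $[\Vor]=1$ and $[\lambda]=\Delta_X(\psi_0)$, averaging gives
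\[
0\ge\gamma\Delta_X(\psi_0)+c\big[\1_{\rm irregular}(1+\Vor)\big]-C\Delta_X(\psi).
\]
This is the first claim, with $F_*$ a linear combination of $\psi$ and $\psi_0$. From \eqref{vor} and \eqref{count} we also get
\begin{equation}\label{lin}
|\Delta_X(\psi_0)|\le C\cN .
\end{equation}

\emph{Step 3. Long bonds.} By a dyadic decomposition, it suffices to prove $|\Delta_X(F)|\le C\rho^C\cN$ when $F$ is supported in $B(0,\rho)$, with $\rho\ge10$ and $\|F\|_{C^2}\le1$.

Call $x$ \emph{$\rho$-regular} if all points of $X\cap B(x,10\rho)$ are regular and have $s\le c\rho^{-10}$. By \eqref{count}, the other points contribute $O(\rho^C\cN)$ to $\Delta_X(F)$.

Let $x$ be $\rho$-regular, and let $s_\rho$ be the sum of $s$ over $X\cap B(x,10\rho)$. Overlapping hexagons determine nearly the same rigid motion. Propagating from $x$, we can therefore label the points of $X\cap B(x,5\rho)$ as $y_v$, $v\in\Lambda$, in such a way that $y_0=x$ and neighbors correspond to neighbors. The labelling is consistent because the accumulated errors are much smaller than $r_0$.

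The distance $|y_v-y_0|$ is a smooth function of the side lengths of a chain of triangles from $0$ to $v$. So for $|v|\le\rho+1$,
\[
|y_v-y_0|-|v|=\sum_e c(v,e)\,(l_e-r_0)+O(\rho^Cs_\rho).
\]
Here $e$ runs over the edges of $\Lambda$ in $B(0,2\rho)$, $l_e$ is the length of the corresponding bond of $X$, and $|c(v,e)|\le C\rho^C$. Averaging over the symmetries of $\Lambda$ which fix $0$, we may take the coefficients invariant under them.

Now expand $F$ and sum over $x$. The symmetries of $\Lambda$ act transitively on its edges. Hence all bonds whose $3\rho$-neighborhood consists of $\rho$-regular points receive the same total coefficient, which is $O(\rho^C)$. The other bonds have density $O(\rho^C\cN)$ by \eqref{count}. Therefore $|\Delta_X(F)|\le C\rho^C(|\Delta_X(\psi_0)|+\cN)$, and \eqref{lin} concludes.
\end{proof}

\begin{lem}\label{lem:N}
$\cN(X)\le C\cE_0(X)$.
\end{lem}
\begin{proof}
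We have $\cE_0\ge0$ by \eqref{UO} and Lemma \ref{lem:heat}. If the claim fails, there are $X_j$ with $\cE_0(X_j)/\cN(X_j)\to0$. By Lemma \ref{lem:geo}, a subsequence of $\Delta_{X_j}/\cN(X_j)$ converges to a continuous linear form $T$ on radial Schwartz functions, with $T(F_*)\ge1$.

By \eqref{UO}, Lemma \ref{lem:heat} and Fatou's lemma, $T(e^{-\alpha|z|^2})=0$ for almost every $\alpha$, hence for every $\alpha$. Differentiating at $\alpha=1$ shows that $T$ vanishes on $|z|^{2j}e^{-|z|^2}$ for all $j$. These functions span the radial Hermite functions, which span a dense subspace. So $T=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
The mean of $\bar e_\omega$ is
\[
\cE:=\cE_0(X)+\Big[\sum_{y\ne x}a(x-y)\Big]+\frac1{2\pi}\operatorname{mean}|E-E_X|^2 .
\]
Write $u=u_1+u_2$ with $u_1\ge0$ supported in $B(0,r_0/2)$, and $u_2$ smooth and radial. Let $\sigma$ be a radial Schwartz function with $\hat\sigma=1$ near $0$ and $\hat\sigma=0$ outside $B(0,1)$. This ball contains no nonzero reciprocal vector of $\Lambda$. By \eqref{E0},
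\[
\cE_0=\Delta_X(u_1)+\frac1{2\pi}\operatorname{mean}|\sigma*E_X|^2+\Delta_X(F)
\]
for a fixed radial Schwartz function $F$. By the last two lemmas, the first two terms on the right, which are nonnegative, are at most $C\cE_0$.

We have $E_X-\sigma*E_X=\mathsf k*X$, where $\mathsf k:=\nabla(\chi*g-\sigma*\chi*g)$ is a Schwartz kernel. For a perfect state, $\mathsf k*X=E_X$. It follows that the nonnegative measure
\begin{multline*}
\mathcal D:=\sum_{x\in X}\delta_x\Big(\1_{\rm irregular}(x)+\sum_{y\ne x}(\psi+u_1+a)(x-y)\Big)\\
+\big(\1_{\dist(\cdot,X)>r_0}+|E-\mathsf k*X|^2\big)\,dx
\end{multline*}
has mean at most $C\cE$. So does $\mathcal D^*:=(1+|\cdot|)^{-3}*\mathcal D$.

The term $\psi$ controls the squares of the occupation numbers, so $m_\omega\le C_0+C\mathcal D^*$. This gives the first inequality.

For the second, by Markov's inequality it suffices to show that $0$ is $(r,\eta')$-perfect when $\mathcal D^*(0)$ is small enough. Suppose that $\mathcal D^*(0)\to0$ along a sequence of states. In every fixed ball there are eventually no holes and no irregular points, and $s\to0$. A subsequence of the configurations thus converges locally to a congruent copy $X_*$ of $\Lambda$. The $a$-energy of $X_*$ is zero, so by (H2) it is a translate of $\Lambda_+$ or $\Lambda_-$. Finally $E\to\mathsf k*X_*=E_{X_*}$ in $L^2_{\rm loc}$.
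\end{proof}

\subsection{The cost of bad blocks}
\begin{lem}\label{lem:bad}
A state on $\T$, or a compact perturbation of a perfect state, which has $j$ bad blocks satisfies $H\ge c\sqrt\delta K j$.
\end{lem}
\begin{proof}
Fix a constant $\eta_0$ such that two points at distance at most $1$ cannot be $(10,\eta_0)$-perfect with different types. We take $\eta\le\eta_0$. If $B$ is bad, one of the following holds in $B^{[2]}$:
\begin{itemize}
\item $\int(m_\omega-C_0)_+>\sqrt\delta K$;
\item the points which are not $(5L,\eta)$-perfect have area at least $\delta K^2/2$;
\item for each $\tau$, the $(10,\eta_0,\tau)$-perfect points have area at least $\delta K^2/2$.
\end{itemize}
In the first two cases we apply Proposition \ref{prop:stab}, having chosen $K_0$ so that $c(5L,\eta)\delta K_0\ge1$.

In the third case, let $q$ be the distance to the set of $(10,\eta_0,+)$-perfect points, truncated at $1$. The Poincar\'e--Sobolev inequality in $B^{[2]}$ gives
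\[
\|\nabla q\|_{L^1}\ge c\,\|q-\operatorname{mean}q\|_{L^2}\ge c\sqrt\delta K.
\]
So $\{0<q<1\}$ has area at least $c\sqrt\delta K$. None of its points is $(10,\eta_0)$-perfect, and Proposition \ref{prop:stab} applies again. The sets $B^{[2]}$ have bounded overlap, which concludes.
\end{proof}

\subsection{Deformed lattices}
\begin{lem}\label{lem:deform}
Let $\omega_*=(X_*,E_*)$ be perfect. Let $\Phi$ be a smooth area-preserving diffeomorphism with $|D\Phi-I|\le\gamma$ and $|D^2\Phi|\le\gamma^2$, where $\gamma$ is small. There is a state $\Phi\omega_*$, with configuration $\Phi(X_*)$, such that $m\le C$ and $|\bar e|\le C\gamma^2$. If $\Phi$ is a translation on $B(x,4)$, this state is the corresponding translate of $\omega_*$ near $\Phi(x)$. If $\Phi$ is affine, it has the periods of $\Phi(X_*)$.
\end{lem}
\begin{proof}
The field $(D\Phi\,E_*)\circ\Phi^{-1}$ has divergence $(\dv E_*)\circ\Phi^{-1}$. For each $x\in X_*$, add to it a field $J_x$ supported in $B(\Phi(x),2)$ such that
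\[
-\dv J_x=2\pi\big(\chi(\cdot-\Phi(x))-\chi(\Phi^{-1}(\cdot)-x)\big).
\]
We obtain $J_x$ from Bogovskii's right inverse of the divergence in a ball, which is linear and preserves smoothness and compact support. The result is a state.

Replacing $\Phi$ by its tangent affine map at a point changes $\bar e$ there by $O(\gamma^2)$. So we may assume that $\Phi$ is affine. The state is then periodic, and its mean energy is a $C^2$ function of $D\Phi\in SL_2(\R)$. By Proposition \ref{prop:stab} this function is minimal at the identity, so it equals $w+O(\gamma^2)$. The nonzero Fourier modes of $e$ contribute $O(\gamma^2)$ to $\kappa*e$, because $\hat\kappa$ is a Schwartz function with double zeros at the nonzero reciprocal vectors.
\end{proof}

Let $n=2pq$ be admissible. The lattice $\Lambda$ has the periods $(pr_0,0)$ and $(0,\sqrt3qr_0)$. A diagonal matrix of determinant one, within $C/\ell$ of the identity, maps them to $(\ell,0)$ and $(0,\ell)$. Lemma \ref{lem:deform} thus provides a state $\omega_\T$ on $\T$ with
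\begin{equation}\label{trial}
H(\omega_\T)\le C,\qquad m_{\omega_\T}\le C .
\end{equation}

\section{Proof of the main results}\label{sec:main}

\subsection{Statement of two intermediate results}
The first result allows us to cut a state along good blocks, and to continue either side by a perfect state of our choice.

\begin{prop}[Screening]\label{prop:screen}
Let $\omega$ be a state on $\T$, and let $A$ be a set of blocks such that all blocks of $\partial A$ are good. Assume that $A^{[1]}$ is small, or that all edge-connected components of $A^c$ are small.

There is a polygonal region $V$ which contains the $K/16$-neighborhood of $A$ and lies in its $K/8$-neighborhood, for the supremum norm. Each edge-connected component of $A^c$ contains exactly one component of $\T\setminus V$. Each boundary curve of $V$ runs along blocks of $\partial A$ of a single type, which we call its type.

Moreover, let $\Omega$ be $V$ or a component of $\T\setminus V$, lifted to the plane if it is small. On each component of $\Omega^c$, let a perfect state be given which has the type of all boundary curves of that component. Then there is a finite state $\omega'$ which equals $\omega$ in $\Omega$ and the given perfect states in $\Omega^c$, except within distance $5L$ of $\partial\Omega$, and which satisfies
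\[
H(\omega')\le\int_\Omega\bar e_\omega+C\delta K N_\Omega,\qquad
\int_Bm_{\omega'}\le C_1K^2\ \text{ for all }B\in(\partial A)^{[1]}.
\]
Here $N_\Omega$ is the number of blocks of $\partial A$ within distance $K$ of $\partial\Omega$.
\end{prop}

The cost $C\delta K$ per block is much smaller than the gain $c\sqrt\delta K$ of Lemma \ref{lem:bad}.

The second result compares the free energy of any piece with the free energy per block of the torus,
\[
f:=N^{-2}\log Z .
\]

\begin{prop}[Perimeter bound]\label{prop:perim}
We have $|f|\le\ep$. If $\Theta\le\delta/K$, then for each type $\tau$, and each piece whose small set lies in a square of side $\ell/4$,
\[
\log Z_\tau(U,M)\le f|U|+C\ep|M| .
\]
\end{prop}

The two propositions are proved in Sections \ref{sec:screen} and \ref{sec:perim}.

\subsection{The Peierls estimate}
\begin{lem}\label{lem:Peierls}
If $\Theta\le\delta/K$, then $\Theta\le\delta/(2K)$.
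\end{lem}
\begin{proof}
\emph{Step 1. One set of blocks.} Let $\mathcal S$ be the union of six rows and six columns of blocks, spaced as evenly as possible. Let $A$ be a connected set which either has at most $N/100$ blocks or contains $\mathcal S$. Let $\mathcal A$ be the event that the blocks of $\partial A$ are good and that at least $c_1|A|$ bad blocks $B$ satisfy $B^{[3]}\subset A$, where $c_1$ is a small numerical constant. We claim that
\begin{equation}\label{Peierls}
\PP(\mathcal A)\le\exp\big(-c\beta\sqrt\delta K|A|\big).
\end{equation}

Let $O_j$ be the edge-connected components of $A^c$. Put $U_j:=O_j\setminus A^{[1]}$ and $M_j:=O_j\cap A^{[1]}$. Proposition \ref{prop:perim} applies to each piece $(U_j,M_j)$.

Given $X\in\mathcal A$, let $V$ be as in Proposition \ref{prop:screen}, and let $\Omega_j\subset O_j$ be the components of its complement. Since $V$ is connected, each $\Omega_j$ has a single boundary curve, of some type $\tau_j$.

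First apply Proposition \ref{prop:screen} with $\Omega=V$. The resulting state still has at least $c_1|A|$ bad blocks, so Lemma \ref{lem:bad} gives
\[
\int_V\bar e\ge(c\sqrt\delta-C\delta)K|A| .
\]
Next apply it with $\Omega=\Omega_j$. This produces a $\tau_j$-completion of $X\cap U_j$. Since $b\ge0$ and $\sum_jN_{\Omega_j}\le C|A|$, we obtain
\[
H(X)+b(X)\ge\sum_jG^{U_j,M_j}_{\tau_j}(X\cap U_j)+(c\sqrt\delta-C\delta)K|A| .
\]
There are at most $C^{|A|}$ choices of the types. Integrating against $\Pi_\T$ and using Proposition \ref{prop:perim} gives
\[
\log\PP(\mathcal A)\le C|A|-(c\sqrt\delta-C\delta)\beta K|A|+f\Big(\sum_j|U_j|-N^2\Big).
\]
The last term is at most $\ep|A^{[1]}|\le9\ep|A|$. This proves \eqref{Peierls} for small $\delta$.

\emph{Step 2. Summation.} There are at most $C^k$ connected sets of $k$ blocks containing a given block. By \eqref{Peierls}, the contribution of short contours to $\Theta$ is at most
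\[
\sum_{k\ge1}Ck^4C^ke^{-c\beta\sqrt\delta Kk}.
\]

Suppose now that there is a long contour. By translation invariance, at the price of a factor $N^2$, we may assume that it meets $\mathcal S$. Let $A$ be the component of $\mathcal S\cup\mathcal B^{[3]}$ which contains $\mathcal S$. The blocks of $\partial A$ are good. The number of bad blocks $B$ with $B^{[3]}\subset A$ is at least $\frac1{49}\max(|A|-12N,\,N/100)\ge c_1|A|$. Hence the probability of a long contour is at most
\[
N^2\sum_{k\ge N}C^ke^{-c\beta\sqrt\delta Kk}.
\]
Both bounds tend to $0$ as $\beta\to\infty$, uniformly in $N$.
\end{proof}

\subsection{Long-range order: proof of Theorem \ref{th1}}
Fix an admissible $n\ge n_0$. The events which enter $\Theta$ do not depend on $\beta$ or $b$. So if we replace $b$ by $tb$, then $\Theta$ is a continuous function of $(\beta,t)\in[\beta_0,\infty)\times[0,1]$.

Take $t=0$ and let $\beta\to\infty$. By \eqref{trial}, the Gibbs measure concentrates on $\{H\le C+1\}$. By Lemma \ref{lem:bad}, such configurations have no bad block when $K_0$ is large. Thus $\Theta\to0$. Lemma \ref{lem:Peierls} and continuity now show that
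\begin{equation}\label{Theta}
\Theta\le\delta/(2K)\qquad\text{for all }\beta\ge\beta_0,\ t\in[0,1].
\end{equation}

It follows that, with probability at least $1-C\delta$, the blocks containing $x$ and $y$ are good and have the same type $\tau$. At a $(5L,\eta,\tau)$-perfect point we have $S=\tau$. By translation invariance and \eqref{good},
\[
\Esp[S(x)S(y)]=\frac1{K^2}\int_{[0,K]^2}\Esp[S(x+z)S(y+z)]\,dz\ge1-C\delta .\qquad\qed
\]

\subsection{Two minimizers: proof of Theorem \ref{th2}}
For a stationary point process $P$ of intensity one, let $\overline W(P)$ be the infimum of $\Esp[\bar e_\omega(0)]$ over the stationary random states whose configuration has law $P$. Put
\[
\overline\cF(P):=\frac\beta2\Big(\overline W(P)+\int b\,d\rho_P\Big)+\mathsf{ent}[P|\Pi].
\]
In Section \ref{sec:add} we check that $\cF_\beta^{a+b}$ and $\overline\cF$ differ by a constant, and that
\begin{equation}\label{varprinc}
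\limsup_{n\to\infty}\Big(-\frac1n\log Z\Big)\le\inf\overline\cF .
\end{equation}

Let $\nu_n:=\PP(\,\cdot\,|\cG_+)$. By \eqref{Theta} and symmetry, $\PP(\cG_+)\ge1/4$. Therefore
\begin{equation}\label{cond}
\Ent(\nu_n|\Pi_\T)+\frac\beta2\Esp_{\nu_n}[H+b]\le-\log Z+\log4 ,
\end{equation}
where $\Ent$ is the relative entropy.

Translate the state by a uniform vector of $\T$ and lift it to the plane. This gives stationary random states, for which $\Esp[m(0)]$ is bounded by Proposition \ref{prop:stab}. Along a subsequence they converge in law, with the fields taken in $H^{-1}_{\rm loc}$, to a stationary random state. Its point process $P_+$ has intensity one, because the second moments are bounded.

The energy is lower semi-continuous, since $u,a,b\ge0$ are. By convexity and \eqref{Shearer} below, the relative entropy in a square of side $r$ is at most $(r+2K)^2\Ent(\nu_n|\Pi_\T)/n$. This bound passes to the limit, and we then let $r\to\infty$. Hence \eqref{cond} and \eqref{varprinc} give $\overline\cF(P_+)\le\inf\overline\cF$.

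As in the previous proof, $\Esp_{P_+}[S(0)]\ge1-C\delta$. We let $P_-$ be the image of $P_+$ under a quarter turn. The concave function in the statement then has two different supergradients at $t=0$. \qed

\section{Screening}\label{sec:screen}
This section proves Proposition \ref{prop:screen}.

\subsection{Choosing the cut}
Let $\rho_0$ be a large constant, fixed below. For each $B\in\partial A$ we choose $t_B\in[K/16,K/8]$, and let $Q_B$ be the square concentric with $B$ of side $K+2t_B$. We require that
\begin{enumerate}
\item the integral of $(m_\omega-C_0)_+$ over the $\rho_0$-neighborhood of $\partial Q_B$ is at most $1$;
\item the points of $\partial Q_B$ which are not $(5L,\eta)$-perfect of the type of $B$ have total length at most $C\delta K$;
\item $|t_B-t_{B'}|\ge50L$ for distinct blocks within three steps of each other.
\end{enumerate}
By \eqref{good} and Fubini's theorem, (1) and (2) hold for at least half of the values of $t_B$ when $\delta$ is small. We choose the $t_B$ one after the other, and (3) excludes a set of measure $O(L)$ each time.

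Let $V:=A\cup\bigcup_BQ_B$. The part of a block of $A^c$ which lies outside $V$ is star-shaped about the center of the block. Two such parts in blocks sharing a side are connected through that side. This gives the claim on components. Blocks whose squares $Q_B$ meet are adjacent, so the type is constant along each boundary curve. By (3), every disc of radius $20L$ meets at most one horizontal and one vertical side of $V$. By (1),
\begin{equation}\label{locbound}
\int_{B(x,1)}m_\omega\le C\qquad\text{whenever }\dist(x,\partial V)\le\rho_0-1,
\end{equation}
with $C$ independent of $\rho_0$.

The boundary curves are contractible and far apart. We treat each of them separately, in the plane. Let $\omega_*$, of type $\tau$, be the perfect state prescribed beyond the curve.

Cover each side of the curve by consecutive segments of length $L$, leaving a length between $5L$ and $6L$ next to each corner. Call a segment \emph{good} if it contains a $(5L,\eta,\tau)$-perfect point. By (2), the part of $\partial\Omega$ which is not covered by good segments has length at most $C(\delta K+L)N_\Omega$.

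\subsection{Changing the translation by shear bands}
Consider a good segment. Take coordinates in which it is $[0,L]\times\{0\}$ and $\Omega$ lies below it. Near the segment, $\omega$ is $\eta$-close to a translate $\omega_*+t$ of $\omega_*$.

Choose $v_1,v_2\in t+\Lambda_\tau$ within distance $1$ of $(10,10)$ and $(-10,10)$ respectively. The line through $(0,0)$ parallel to $v_1$ and the line through $(L,0)$ parallel to $v_2$ form a triangle with the segment. Its apex $z=(z_1,z_2)$ lies in $[L/4,3L/4]^2$.

Let $d_i$ be the signed distance to the $i$-th line, positive on the side of the triangle. Let $\zeta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
\Phi_i(x):=x+\zeta\big(d_i(x)/\sqrt L\big)\,v_i .
\]
Since $v_i$ is parallel to the $i$-th line, $\Phi_i$ is a shear, and it preserves area. By Lemma \ref{lem:deform}, the state $\omega^i:=\Phi_i\omega_*$ equals $\omega_*$ where $d_i\le-4$, and equals $\omega_*+v_i=\omega_*+t$ where $d_i\ge\sqrt L+4$. It satisfies $|\bar e|\le C/L$, and $\bar e$ vanishes outside a band of width $C\sqrt L$. Hence
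\begin{equation}\label{band}
\int_{[0,L]^2}|\bar e_{\omega^i}|\le C\sqrt L .
\end{equation}

We now form a patchwork. We use $\omega$ in $\Omega$. Above each good segment we use $\omega^1$ in $[0,z_1]\times[0,L]$ and $\omega^2$ in $[z_1,L]\times[0,L]$. We use $\omega_*$ in the rest of $\Omega^c$.

The \emph{seam} $\Sigma$ consists of the part of $\partial\Omega$ not covered by good segments, and of the parts of the edges of the patches which lie within $C\sqrt L$ of a vertex of a triangle. Away from $\Sigma$, the states on the two sides of an edge coincide near that edge, except along the good segments, where both are $\eta$-close to $\omega_*+t$. Since $L=\delta^{-2}$ and $K_0$ is large,
\begin{equation}\label{seam}
\operatorname{length}(\Sigma)\le C(\delta K+L+K/\sqrt L)N_\Omega\le C\delta KN_\Omega .
\end{equation}

Define a field $E^0$ by combining the fields of the patches with the partition of unity $\chi*\1_{\rm patch}$. Define a configuration $X^0$ by taking in each patch the points of its state, with two adjustments. Along a good segment, away from $\Sigma$, the points of $\omega$ and of $\omega_*+t$ are paired; we keep the first of a pair if the second lies in $\Omega$, and the second otherwise. We also delete all points within distance $1$ of $\Sigma$.

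The pair $(X^0,E^0)$ violates Gauss's law by
\[
\mu:=\chi*X^0-1+\frac1{2\pi}\dv E^0 .
\]
Within distance $3$ of $\Sigma$, $\mu$ is bounded in $L^2$ of every unit ball, by \eqref{locbound}. Elsewhere it is supported near the good segments, where its $L^2$ norm tends to $0$ with $\eta$.

The integral of $\mu$ along one curve is an integer. Indeed, continue the patchwork of that curve to the whole plane. Outside a large disc it coincides with a state, either $\omega$ or $\omega_*$. So $\int\mu$ is a difference of numbers of points.

Define $\bar e$ for $(X^0,E^0)$ by the same formula as for states. By \eqref{locbound}, \eqref{band} and \eqref{seam}, for $\eta$ small enough,
\begin{equation}\label{patch}
\int\bar e_{(X^0,E^0)}\le\int_\Omega\bar e_\omega+C\delta KN_\Omega .
\end{equation}

\subsection{Restoring Gauss's law}
First move the small part of $\mu$ carried by each good segment to one of its ends. This is done by adding a field supported near the segment, whose norm tends to $0$ with $\eta$. It costs at most $1$ per segment.

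Let $(p_j)$ be a maximal $1$-separated subset of the seam of the curve. We can now write $\mu=\sum_j\mu_j$, with $\mu_j$ supported in $B(p_j,4)$ and $\|\mu_j\|_{L^2}\le C$.

Join the $p_j$ by a tree. Its edges have length at most $3$, except for at most two edges per good segment. These have length at most $L$ and join the apex to the ends of the segment.

For each edge $e=(p,p')$ there is a field $J_e$ such that
\[
-\dv J_e=2\pi\big(\chi(\cdot-p)-\chi(\cdot-p')\big),\qquad|J_e|\le\frac{C}{1+\dist(\cdot,\{p,p'\})},
\]
supported within distance $|p-p'|+1$ of the edge. To build it, average the unit flows along the broken lines from $p$ to $p'$ through a uniform point of a perpendicular bisector of length $|p-p'|$, convolve with $\chi$, and multiply by $-2\pi$. The supports have bounded overlap, and $\|J_e\|_{L^2}^2\le C\log(2+|p-p'|)$.

Enumerate the vertices in depth-first order. Let $\xi$ be uniform in $[0,1)$, and put
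\[
\sigma_j:=\sum_{i\le j}\int\mu_i,\qquad n_j:=\lfloor\sigma_j+\xi\rfloor-\lfloor\sigma_{j-1}+\xi\rfloor,\qquad r_j:=\int\mu_j-n_j .
\]
Then $|n_j|\le C$. The partial sums of the $r_j$ have mean zero and modulus at most $1$, and the total sum is zero.

For each $j$, remove $n_j$ points of $X^0$ from $B(p_j,\rho)$. If $n_j<0$, add instead $|n_j|$ points there, at distance at least $c$ from all others. This is possible for a large constant $\rho$. Indeed, the ball contains at least $c\rho^2$ points of $X^0$ in $\Omega^c$, and only $C\rho$ of the $p_i$ lie in $B(p_j,2\rho)$. We fix $\rho_0:=\rho+3R$.

The function $\mu_j$, corrected by the charges of these points and by $-r_j\chi(\cdot-p_j)$, has integral zero. We cancel it by a field of bounded $L^2$ norm supported in $B(p_j,\rho+1)$. By \eqref{locbound}, these operations cost at most $C$ for each $j$.

There remains $\sum_jr_j\chi(\cdot-p_j)$. It is cancelled by $J:=\sum_eq_eJ_e$, where $q_e$ is, up to sign, the sum of the $r_j$ over the subtree below $e$. A subtree is an interval of the enumeration. So $|q_e|\le2$, and $q_e$ has mean zero. Since $E^0$ does not depend on $\xi$, we can choose $\xi$ so that
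\[
\int E^0\cdot J\le0 .
\]
The additional cost of $J$, summed over all curves, is then at most
\[
C\operatorname{length}(\Sigma)+C\frac{K\log L}{L}N_\Omega\le C\delta KN_\Omega .
\]

We have obtained a state $\omega'$, and its energy bound follows from \eqref{patch}. All the modifications are locally bounded and lie within distance $5L$ of $\partial\Omega$. Together with \eqref{good}, this gives the bound on $m_{\omega'}$. \qed

\section{Free energy of regions of arbitrary shape}\label{sec:perim}
This section proves Proposition \ref{prop:perim}.

\subsection{Volume estimates and gluing}
\begin{lem}\label{lem:vol}
Let $\omega=(X,E)$ be a state on $\T$, and let $G$ be a set of blocks with $\int_Gm_\omega\le CK^2|G|$. Put $Y:=X\setminus G$. Then
\[
\int\1_{|Y\cup Y'|=n}\,e^{-\frac\beta2(H+b)(Y\cup Y')}\,d\Pi_G(Y')\ \ge\ e^{-\frac\beta2(H(\omega)+b(Y))-C\vartheta\beta K^2|G|}.
\]
\end{lem}
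\begin{proof}
Move each $x\in X\cap G$ independently to a uniform point $x+\xi_x$ of a square of side $1/\beta$, contained in $G$ and having $x$ as a corner. The law of the new points has relative entropy at most $C(\log\beta)K^2|G|$ with respect to $\Pi_G$.

Gauss's law is restored by adding $2\pi\sum_x\xi_x\int_0^1\chi(\cdot-x-t\xi_x)\,dt$ to $E$. The field energy and the $a$-energy change by at most $CK^2|G|/\beta$. For a pair of points at distance $r$, the expected increase of $u$ is at most
\[
C\min\Big(1,\frac1{\beta r}\Big)\le\frac{C(1+u(r))}{\log\beta},
\]
and it is zero for $r\ge3$. The pairs with a point in $G$ contribute at most $Cb_0K^2|G|$ to $b$. Passing to the canonical field decreases $H$. We conclude by Jensen's inequality.
\end{proof}

Apply this to \eqref{trial} with $G=\T$. Since $H$ and $b$ are nonnegative, we get
\begin{equation}\label{apriori}
-C\vartheta\beta K^2\le f\le0 ,
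\end{equation}
and in particular $|f|\le\ep$.

\begin{lem}\label{lem:glue}
Let $(U_1,M_1)$ be an inner piece and $(U_2,M_2)$ an outer piece, with compatible lifts. Assume that $(U_1\cup M_1)^{[1]}$ is disjoint from $U_2\cup M_2$. Then
\[
fN^2\ge\log Z_\tau(U_1,M_1)+\log Z_\tau(U_2,M_2)-\ep\,\big(N^2-|U_1|-|U_2|\big).
\]
\end{lem}
\begin{proof}
Let $\omega_1,\omega_2$ be $\tau$-completions of $Y_1\subset U_1$ and $Y_2\subset U_2$. Both equal $\omega_\tau$ on a layer of blocks which separates the two pieces. So they glue into a state on $\T$ of energy $H(\omega_1)+H(\omega_2)$. The bounds imposed on the margins allow us to apply Lemma \ref{lem:vol} with $G=(U_1\cup U_2)^c$. We optimize over the completions and integrate over $Y_1,Y_2$.
\end{proof}

\subsection{The lower bound}
Let $\nu$ be a law on configurations in $\T$ which is invariant under the $N^2$ translations of the grid of blocks. For every set $U$ of blocks,
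\begin{equation}\label{Shearer}
\Ent(\nu_U|\Pi_U)\le\frac{|U|}{N^2}\Ent(\nu|\Pi_\T).
\end{equation}
This is Shearer's inequality for relative entropy, see \cite{MT}. To prove it, order the blocks and apply the chain rule to each translate of $U$. Each conditional relative entropy increases when one conditions on all the earlier blocks of $\T$, and each block lies in $|U|$ translates.

We write $Z_\tau(U):=Z_\tau(U,U^{[1]}\setminus U)$, and similarly $G^U_\tau$. Note that $Z_\tau(\emptyset)=1$.

\begin{lem}\label{lem:lower}
Assume $\Theta\le\delta/K$. Let $U$ be a set of blocks such that $U$ or $U^c$ lies in a square of side $\ell/3$, with any choice of lift. For each $\tau$ there is $U'\subset U$ such that
\[
\log Z_\tau(U')\ge f|U|-C\ep(|\partial U|+1)+\ep|U\setminus U'| .
\]
\end{lem}
\begin{proof}
\emph{Step 1. A translation-invariant phase.} Let $\nu:=\PP(\,\cdot\,|\cG_\tau)$. A quarter turn exchanges $\cG_+$ and $\cG_-$, so $\PP(\cG_\tau)\ge1/4$. This is the only use of the symmetry. The law $\nu$ is invariant under the translations of the grid and satisfies \eqref{cond}. With \eqref{apriori}, this gives $\Esp_\nu[H]\le C\vartheta\ell^2$.

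Choose $\eta'$ so that $|\bar e|\le\delta/(2K)$ at $(R,\eta')$-perfect points. Recall that $\bar e\ge-w$ everywhere. By Proposition \ref{prop:stab}, for $\vartheta$ small enough, every block $B$ satisfies
\begin{equation}\label{blockmean}
\Esp_\nu\int_B\bar e\le\delta K,\qquad\Esp_\nu\int_B\bar e_-\le\delta K ,
\end{equation}
where $\bar e_-$ is the negative part.

\emph{Step 2. Cutting around the contours.} For $X\in\cG_\tau$, let $U'(X)$ be obtained from $U$ by removing the fillings of all contours whose filling meets $\partial U$. Let $k:=|U\setminus U'|$. Then
\[
\Esp_\nu[k]\le4\Theta|\partial U|\le4\delta|\partial U|/K,\qquad|\partial U'|\le|\partial U|+8k .
\]
Each connected component of $U\setminus U'$ meets $\partial U$. So for a given $k$ there are at most $C^{k+|\partial U|}$ possible sets $U'$.

The blocks of $\partial U'$ lie outside all fillings, so they are good of type $\tau$. Apply Proposition \ref{prop:screen} with $A=U'$ and $\Omega=V$. It yields a $\tau$-completion of $X\cap U'$. Since $U'\subset V\subset U^{[1]}$, $\bar e\ge-w$ and $b\ge0$, we obtain
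\[
G_\tau^{U'}(X\cap U')\le\int_{U^{[1]}}\bar e+\int_{U^{[1]}\setminus U}\bar e_-+\sum_{x\in X\cap U}\sum_{y\ne x}b(x-y)+C\delta K|\partial U|+CK^2k .
\]

\emph{Step 3. Entropy.} For $Y\subset U$, let
\[
\Psi(Y):=\min_{U'}\Big(\frac\beta2G_\tau^{U'}(Y\cap U')+\beta K^2|U\setminus U'|\Big),
\]
where $U'$ runs over the sets which can occur in Step 2. By Step 2, \eqref{blockmean} and translation invariance,
\[
\Esp_\nu[\Psi(X\cap U)]\le\frac{|U|}{N^2}\,\frac\beta2\,\Esp_\nu[H+b]+C\ep|\partial U| .
\]
The Gibbs variational inequality, \eqref{Shearer} and \eqref{cond} now give
\begin{multline*}
\log\sum_{U'}e^{-\beta K^2|U\setminus U'|}Z_\tau(U')\ \ge\ \log\int e^{-\Psi}d\Pi_U\\
\ge\ -\Ent(\nu_U|\Pi_U)-\Esp_\nu[\Psi]\ \ge\ f|U|-C\ep(|\partial U|+1).
\end{multline*}
Finally $\sum_{U'}e^{-\beta K^2|U\setminus U'|/2}\le2C^{|\partial U|}$ and $\beta K^2/2\ge\ep$. So one of the sets $U'$ satisfies the claim.
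\end{proof}

\subsection{The upper bound: proof of Proposition \ref{prop:perim}}
Let $(U,M)$ be a piece. We may assume $M\ne\emptyset$, since otherwise $U$ is empty or the whole torus and there is nothing to prove.

Let $\tilde U$ be the complement of $(U\cup M)^{[2]}$. Since $U^{[1]}\subset U\cup M$, we have
\[
|\partial\tilde U|\le C|M|,\qquad N^2-|U|-|\tilde U|\le C|M| .
\]
Let $U'\subset\tilde U$ be given by Lemma \ref{lem:lower}, for the lift fixed with $(U,M)$. One of the pieces $(U,M)$ and $(U',U'^{[1]}\setminus U')$ is inner and the other is outer, and Lemma \ref{lem:glue} applies to them. The terms $\ep|\tilde U\setminus U'|$ in the two lemmas cancel, and we get
\[
fN^2\ge\log Z_\tau(U,M)+f|\tilde U|-C\ep|M| .
\]
Since $|f|\le\ep$, this is the desired bound. \qed

\section{Additional proofs}\label{sec:add}

\subsection{Identification of the energy}
We use the following description of the renormalized energy \cite[Sections 2 and 3]{LS}. The quantity $\mathbb W(P)$ is the infimum, over stationary random fields $E'$ with $-\dv E'=2\pi(X-1)$, of
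\[
\lim_{r\to0}\Big(\frac1{2\pi}\Esp|E'_r|^2-g(r)\Big),\qquad E'_r:=E'-\nabla(g-g(r))_+*X,
\]
where the expectation is per unit area. When it is finite, the number of points in a bounded set has a finite second moment. The same is true when $\overline W(P)$ is finite, because $u\ge c$ near $0$.

The map $E'\mapsto E:=E'-\nabla(g-\chi*g)*X$ is a bijection onto the stationary solutions of \eqref{Gauss}. We have $E'_r=E+\nabla k_r*X$ with $k_r:=g*(\sigma_r-\chi)$, where $\sigma_r$ is the uniform probability measure on $\partial B(0,r)$. The kernel $k_r$ has compact support. Integrating by parts gives
\[
\frac1{2\pi}\Esp|E'_r|^2=\frac1{2\pi}\Esp|E|^2+\int u_r\,d\rho_P+u_r(0)-2\int k_r,
\]
where $u_r:=g*\sigma_r*\sigma_r-g*\chi*\chi$. As $r\downarrow0$, $u_r$ increases to $u$, the difference $u_r(0)-g(r)$ is constant, and $\int k_r$ converges. Hence $\mathbb W(P)+\int a\,d\rho_P=\overline W(P)+\text{const}$.

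\subsection{Proof of \eqref{varprinc}}
This is a crude screening, in the manner of \cite{LS}. Let $(X,E)$ be a stationary random state of finite energy, whose point process $P$ has finite entropy. Let $\ell_1:=\ell^{2/5}$, and let $Q$ be the square of side $\ell-2\ell_1$ centered in a period square of $\T$.

Let $\mathsf M$ be the integral of $m$ over the unit neighborhood of $\partial Q$. Its expectation is $O(\ell)$, so the event $\{\mathsf M\le\ell^{11/10}\}$ has probability tending to one. We condition on it. The expected energy $e$ in $Q$, the expected $b$-energy in $Q$, and the relative entropy of $X\cap Q$ remain at most $\ell^2$ times their densities for the stationary state, up to $o(\ell^2)$.

Keep the points $X\cap Q$ and the field $E^0:=(\chi*\1_Q)E$. The charge
\[
\mu:=\chi*(X\cap Q)-\1_Q+\frac1{2\pi}\dv E^0
\]
lies within distance $1$ of $\partial Q$, and $\|\mu\|_{L^2}^2\le C\ell^{11/10}$.

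Divide the frame around $Q$ into a chain of rectangles $R_j$ with sides comparable to $\ell_1$. Split $\mu$ into parts $\mu_j$ adjacent to them. We have $|\int\mu_j|\le C\ell^{3/4}\ll\ell_1^2$. Choose integers $n_j$ such that the partial sums of $n_j+\int\mu_j-\operatorname{area}(R_j)$ are bounded by $1$ and the total sum is zero. Divide $R_j$ into $n_j$ rectangles of equal area and bounded aspect ratio, and put one point in each, anywhere in a disc of small fixed radius about its center. There are now $n$ points in all.

We restore Gauss's law by solving Neumann problems in the small rectangles, in the unit neighborhoods of the $R_j$, and in pairs of consecutive $R_j$. By Poincar\'e's inequality, the added field has squared norm at most $C(\ell\ell_1+\ell_1^2\|\mu\|_{L^2}^2)=o(\ell^2)$. The new pair interactions are $o(\ell^2)$, and the prescribed configurations in the frame have Poisson probability $e^{-o(\ell^2)}$.

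The Gibbs variational inequality therefore gives
\[
-\frac1n\log Z\le\frac\beta2\Big(\Esp[\bar e(0)]+\int b\,d\rho_P\Big)+\mathsf{ent}[P|\Pi]+o(1).
\]
Optimizing over the state proves \eqref{varprinc}. \qed

\subsection{Proof of Theorem \ref{th3}}\label{sec:substrate}
We run the proof of \eqref{Theta} with $a=b=0$, and with the term $\sum_x\mathsf v(x)\delta_x$ added to $e_\omega$. Constants now depend on $\mathsf v$ and $k$. The changes are as follows.

\emph{Perfect states.} The prime $2$ is inert in the Eisenstein integers. So the only vectors of length $r_0$ in $\Lambda/k$ are the six shortest vectors of $\Lambda$. The congruent copies of $\Lambda$ contained in $\Lambda/k$ are therefore the $k^2$ translates $\Lambda+\tau$, with $\tau\in(\Lambda/k)/\Lambda$. These are the perfect states, and each has its own type.

\emph{Stability.} Proposition \ref{prop:stab} holds for states whose periods lie in $\Lambda/k$, and for compact perturbations of perfect states. In its proof, $\mathsf v(x)$ replaces the $a$-energy of $x$. In the compactness argument we first bring the base point into a bounded set by a translation of $\Lambda/k$. The limit $X_*$ then lies in $\Lambda/k$. In the third case of Lemma \ref{lem:bad}, we compare the most frequent type with the union of the others.

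\emph{Blocks.} We take rectangular blocks with sides $pr_0$ and $\sqrt3qr_0$, where $p,q$ are large fixed integers with $|p-\sqrt3q|\le1$, and we put $K:=pr_0$. The translations of this grid form the sublattice $\Gamma$. They preserve $\PP$ and every type. In \eqref{trial} we use a perfect state.

\emph{Screening.} A perfect state is now determined by its type, so $t=0$ in Section \ref{sec:screen}. We take $\omega^1=\omega^2=\omega_*$, and Lemma \ref{lem:deform} is not needed. Since $\mathsf v$ is bounded and Lipschitz, the other estimates of Sections \ref{sec:screen} and \ref{sec:perim} are unchanged.

\emph{Symmetry.} The measure $\PP$ is invariant under $\Lambda/k$. So the expected fraction of the area which is $(5L,\eta,\tau)$-perfect does not depend on $\tau$. If $\Theta\le\delta/K$, this fraction differs from $\PP(\cG_\tau)$ by at most $C\delta$. Hence $\PP(\cG_\tau)\ge1/(2k^2)$, which replaces the bound $1/4$ in Lemma \ref{lem:lower}.

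Thus \eqref{Theta} holds. Except on an event of probability at most $\delta$, one of the events $\cG_\tau$ occurs. For that $\tau$, the expected fraction of the particles which are not within distance $\eta$ of $\Lambda+\tau$ is at most $C\delta$. The function $e^{i\xi\cdot x}$ is constant on $\Lambda+\tau$. The expectation in the theorem is therefore at least $1-C(\delta+\eta)$. \qed

\end{document}
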